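\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\co}{\colon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\kk}{\Bbbk}
\newcommand{\un}{\mathbf{1}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\bb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ee}{\mathcal{E}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\ttt}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
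\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\labela}{\renewcommand{\labelenumi}{{\rm (\alph{enumi})}}}
\newcommand{\labeli}{\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}}

\begin{document}
\title{On the lifting of braided fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof, Nikshych and Ostrik proved in 2005 that a braided fusion category of non-zero dimension over an algebraically closed field $\kk$ of characteristic $p$ lifts to characteristic zero. We remove the hypothesis on the dimension: every braided fusion category over $\kk$ is the reduction of a braided fusion category over $W(\kk)[\zeta]$, where $\zeta$ is a root of unity of $p$-power order. The proof rests on the local structure of the coend at its counit. It also shows that a braided fusion category has the same deformations as its M\"uger center. As a consequence, every fusion ring which has a braided categorification in positive characteristic has one over $\mathbb{C}$. We further show that, in every characteristic, there are only finitely many braided fusion categories of a given rank.
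\end{abstract}
\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section*{Introduction}
Let $\kk$ be an algebraically closed field of characteristic $p>0$, with ring of Witt vectors $W$. Extending a theorem of Etingof and Gelaki on Hopf algebras~\cite{EG1}, Etingof, Nikshych and Ostrik \cite[Section 9]{ENO} showed that a fusion category over~$\kk$ of non-zero dimension lifts to $W$, together with its braiding if it has one. Many questions about such categories are thereby reduced to characteristic zero; see \cite{EG2,Et3} for more on reduction and lifting. The hypothesis on the dimension makes the obstruction groups vanish. It fails for the Verlinde category $\Ver_p$ when $p\geq 5$, and indeed for every symmetric fusion category without a super fiber functor~\cite{Os}. In dimension zero the Drinfeld center is no longer semisimple, as Brugui\`eres and Virelizier showed for pivotal categories~\cite{BV}, and obstructions do occur: for $p\geq 5$, the category $\Ver_p$ has no braided lift to $W$.

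In this paper, we prove that braided fusion categories always lift, provided that a root of unity is adjoined to $W$. Given a braided fusion category $\bb$ over $\kk$, of arbitrary dimension and not necessarily pivotal, we show the following:
\begin{enumerate}
\labeli
\item $\bb$ is the reduction of a braided fusion category over $W[\zeta]$, for some root of unity $\zeta$ of $p$-power order.
\item Every deformation of the M\"uger center of $\bb$ extends to $\bb$, uniquely up to equivalence.
\item Only finitely many braided fusion categories over $\kk$ have the same rank as~$\bb$.
\item A symmetric fusion subcategory of $\bb$ without non-trivial integral fusion subcategories is a direct factor of $\bb$, and is the reduction of a modular category of characteristic zero.
\end{enumerate}
Statement (iii) extends to positive characteristic the rank-finiteness theorem of Jones, Morrison, Nikshych and Rowell~\cite{JMNR}. Earlier results in low rank are in \cite{EOV,Cz}. The standard examples of (i) in dimension zero are the Verlinde categories of simple algebraic groups, which lift by means of quantum groups. Our proof does not use a list of examples. In fact, Newton~\cite{Ne} recently found a counterexample to the conjectural classification of semisimple symmetric tensor categories proposed in~\cite{CEO}. The braiding is used throughout, and we do not decide whether fusion categories without a braiding always lift.

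As in \cite{BV}, the main tool is the coend. The deformations of $\bb$ are governed by the homology of its coend, viewed as an augmented algebra. Near the counit, this algebra coincides with the coend of the M\"uger center. This gives (ii) and reduces (i) to symmetric categories. For these, Ostrik's theorem~\cite{Os} allows us to use Lie theory in $\Ver_p$. We show that the number of obstructions is at most the number of invariant quadratic forms on a certain Lie algebra, and that these forms deform the braiding. Hence the deformation ring has positive Krull dimension. But this ring is generated over $W$ by roots of unity, so it must have a point of characteristic zero.

This last step, which combines a lower bound on the dimension with a finiteness statement, is borrowed from the deformation theory of Galois representations (see~\cite{KW}). The idea of deforming a braiding through the tensor product functor is due to Yetter~\cite{Ye}; see also \cite{FGS}. The homology of symmetric algebras in $\Ver_p$ was computed by Etingof~\cite{Et2}, and the Drinfeld center of $\Ver_p$ is studied in~\cite{GO}. Our bound on the number of obstructions is closely related to the recent computation by Etingof and Hu~\cite{EH} of the Chevalley--Eilenberg cohomology of linearly reductive Lie algebras in the even part of $\Ver_p$. We need only low degrees, but inside an arbitrary symmetric fusion category, and we give a direct proof.

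\subsection*{Organization of the text}
Section~\ref{sec-prelim} fixes our conventions on fusion categories and their deformations. The results are stated in Section~\ref{sec-main}. Section~\ref{sec-tools} collects the general tools: homology of algebras, Hopf subalgebras, coends, obstruction classes, and the double twist. The proofs are given in Section~\ref{sec-proofs}.

\section{Braided and symmetric fusion categories}\label{sec-prelim}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$ and $W=W(\kk)$. Associativity constraints are omitted from formulas. In a symmetric category, a multilinear formula written with elements stands for the corresponding equality of morphisms. Our general reference is \cite{EGNO}.

\subsection{Fusion categories}
Following \cite{BV}, a \emph{fusion category} over a commutative ring $R$ is an $R$-additive rigid monoidal category with a finite set $I$ of objects such that $\un\in I$, every object is a finite direct sum of elements of $I$, and, for $i,j\in I$, the module $\Hom(i,j)$ is free on $\id_i$ if $i=j$ and zero otherwise. The cardinality of $I$ is the \emph{rank}. The Grothendieck ring with its basis $I$ is the \emph{fusion ring}. It is unchanged by extension of scalars, and so is the Frobenius--Perron dimension $\FP$. A fusion category is \emph{integral} if $\FP$ takes integer values.

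Let $\bb$ be a braided fusion category over a field, with braiding $c$. We write $\gamma_{X,Y}=c_{Y,X}c_{X,Y}$ for the double braiding. An object $X$ is \emph{transparent} if $\gamma_{X,Y}=\id$ for all $Y$. The transparent objects form a symmetric fusion subcategory, the \emph{M\"uger center} of $\bb$. Over an algebraically closed field, we call $\bb$ \emph{modular} if its M\"uger center is trivial. By \cite{Sh}, this agrees with the definition used in \cite{BV}, namely that the canonical pairing of the coend is non-degenerate. No ribbon structure is required.

\subsection{Deformations}
A \emph{test ring} is a complete Noetherian local $W$-algebra $R$ with residue field $\kk$. Its maximal ideal is denoted by $\fm_R$.

Let $\bb$ be a braided fusion category over $\kk$. Choose bases of the spaces $\Hom(l,i\otimes j)$ for $i,j,l\in I$, using the unit constraints when $i$ or $j$ is $\un$. The associator and the braiding then become finite families of matrices. For a test ring $R$, let $\bb_R$ be the $R$-additive category with the same set $I$, and with the bifunctor $\otimes$ whose multiplicity modules are free on the chosen bases. A \emph{deformation} of $\bb$ over $R$ is an associator and a braiding on $\bb_R$, with identity unit constraints, which reduce to those of $\bb$ modulo $\fm_R$.

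A deformation is rigid. Indeed, lift the evaluation and the coevaluation of $i\in I$ arbitrarily. The two zigzag composites are units of $R$. After rescaling, one of them is $1$. The other is then idempotent, so it is $1$ too. Thus a deformation is a braided fusion category over $R$.

A \emph{gauge transformation} is a natural automorphism of the functor $\otimes$ of $\bb_R$ which is the identity modulo $\fm_R$ and whenever one argument is $\un$. Gauge transformations act on deformations by change of bases. A deformation of $\bb$ restricts to a deformation of each fusion subcategory $\aaa$. A \emph{first order deformation} is a deformation over $\kk[t]/(t^2)$. It is \emph{trivial on $\aaa$} if its matrices on $\aaa$ do not involve $t$. A gauge transformation is \emph{trivial on $\aaa$} if it is the identity on $\aaa\times\aaa$.

\subsection{Symmetric fusion categories}\label{sect-sym}
The \emph{Verlinde category} $\Ver_p$ is the quotient of $\Rep_\kk(\mathbb{Z}/p)$ by the negligible morphisms. It is a symmetric fusion category, whose simple objects $L_1=\un,L_2,\dots,L_{p-1}$ are the images of the Jordan blocks. They are self-dual. If $p>2$, then $L_{p-1}$ is an odd line, $L_{p-1}\otimes L_n=L_{p-n}$, and $L_n\otimes L_n$ contains $L_3$ for $1<n<p-1$. From the description by Jordan blocks, $\Lambda^nL_n=\un$ and $\Lambda^jL_n=0$ for $n<j<p$. Tensoring with the odd line gives
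\begin{equation}\label{eq-sym}
\Sym^{p-n}L_n\simeq L_{p-1}^{\otimes (n-1)},\qquad \Sym^jL_n=0\quad\text{if } n\geq 2\text{ and } j>p-n.
\end{equation}

By Ostrik's theorem \cite[Theorem 1.5]{Os}, every symmetric fusion category $\ee$ over~$\kk$ admits a symmetric tensor functor $F\co\ee\to\Ver_p$. We fix one. It is exact and faithful. We say that an object $M$ of $\ee$ is \emph{ordinary} if $FM$ is a sum of copies of $\un$, and \emph{invariantless} if $\Hom(\un,FM)=0$.

We call a symmetric fusion category \emph{classical} if it has the form $\Rep(H,\epsilon)$. Here $H$ is a finite linearly reductive group scheme over $\kk$, and $\epsilon\in H(\kk)$ is a central element with $\epsilon^2=1$ which defines the parity of the representations. By Nagata's theorem \cite[IV, \S3, 3.6]{DG}, $H=H^0\rtimes\Gamma$, where $H^0$ is diagonalizable and $\Gamma$ is a finite group of order prime to $p$. So there are finitely many classical categories with a given fusion ring. The same semidirect product is defined over $W$. Its group algebra is a product of matrix algebras over $W$, because this holds modulo $p$. Hence a classical category has a symmetric deformation over $W$.

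If $p\leq 3$, every symmetric fusion category is classical. This follows from Ostrik's theorem and Tannakian reconstruction \cite{De1}, since $\Ver_2$ and $\Ver_3$ are the categories of vector spaces and of super vector spaces, and since linearly reductive supergroup schemes in odd characteristic are purely even \cite{Mas}.

\section{Main results}\label{sec-main}
Let $\bb$ be a braided fusion category over $\kk$. No assumption is made on $p$ or on the dimension of $\bb$. The theorems and corollaries below are proved in Section~\ref{sec-proofs}.

\begin{thm}\label{thm-lift}
There is a root of unity $\zeta$ of $p$-power order, in an algebraic closure of the fraction field of $W$, such that $\bb$ has a deformation over the discrete valuation ring $W[\zeta]$.
\end{thm}

We call such a deformation a \emph{lift} of $\bb$. Extending scalars to the algebraic closure gives its \emph{generic fiber}, a braided fusion category of characteristic zero with the same fusion ring as $\bb$.

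The deformations of $\bb$ are controlled by its transparent objects:

\begin{thm}\label{thm-center}
Let $\ee$ be the M\"uger center of $\bb$ and $R$ be a test ring. Every deformation of $\ee$ over $R$ extends to a deformation of $\bb$ over $R$. The extension is unique up to a gauge transformation which is trivial on $\ee$.
\end{thm}

The deformation of $\ee$ in this theorem need not be symmetric.

In dimension zero, $\bb$ may have non-trivial first order deformations (see Lemma~\ref{lem-first-sym}). Nevertheless, the finiteness part of Ocneanu rigidity remains true:

\begin{thm}\label{thm-finite}
Up to braided equivalence, there are finitely many braided fusion categories over $\kk$ with a given fusion ring.
\end{thm}

\begin{cor}\label{cor-rank}
\begin{enumerate}
\labela
\item The fusion ring of $\bb$ is that of a braided fusion category over $\mathbb{C}$. In particular, the Frobenius--Perron dimensions of the objects of $\bb$ are cyclotomic integers.
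\item Up to braided equivalence, there are finitely many braided fusion categories over $\kk$ of a given rank. Their fusion rings belong to a finite list which depends only on the rank, and not on $\kk$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor-split}
Let $\sss$ be a symmetric fusion category over $\kk$ whose only integral fusion subcategory is the trivial one. Then:
\begin{enumerate}
\labela
\item The generic fiber of every lift of $\sss$ is modular.
\item If $\sss$ is a fusion subcategory of $\bb$, with the induced braiding, then $\bb$ is braided equivalent to $\sss\boxtimes\bb_0$ for some fusion subcategory $\bb_0$ of $\bb$.
\end{enumerate}
\end{cor}

\begin{exa}
Let $G$ be a group and $M$ be a finite dimensional $\kk G$-module. Assume that the tensor powers of $M\oplus M^*$ have, up to isomorphism, finitely many indecomposable summands of dimension prime to $p$. Modulo negligible morphisms, these summands are the simple objects of a symmetric fusion category. By Corollary~\ref{cor-rank}, their tensor product rules, with the indecomposable summands of dimension divisible by $p$ discarded, are the fusion rules of a complex braided fusion category. For $G=\mathbb{Z}/p$, this is the familiar relation between Jordan blocks and quantum $\mathfrak{sl}_2$.
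\end{exa}

\begin{rem}
The root of unity in Theorem~\ref{thm-lift} cannot be omitted. Let $\ee$ be symmetric and not integral, for instance $\ee=\Ver_p$ with $p\geq 5$. In a deformation of $\ee$ over $W$, the scalars $z_i$ of Lemma~\ref{lem-vafa} below would be roots of unity in $1+pW$, hence equal to $1$. Then $\gamma^2=\id$ by \eqref{eq-z}, and $\gamma=\id$ since $\gamma\equiv\id$ modulo $p$. This is impossible, because symmetric fusion categories of characteristic zero are integral~\cite{De2}.
\end{rem}

\section{Coends and obstructions}\label{sec-tools}
In this section, $\bb$ is a braided fusion category over $\kk$. Sections~\ref{sect-tor}--\ref{sect-coend} concern algebras in $\bb$. Sections~\ref{sect-obs} and~\ref{sect-twist} concern deformations of $\bb$.

\subsection{Homology of augmented algebras}\label{sect-tor}
Let $A$ be an algebra in $\bb$ with an augmentation $A\to\un$, of kernel $A^+$. We write $\Tor(A)=\bigoplus_n\Tor_n(A)$ for the homology of the bar complex $(A^{\otimes n})_{n\geq0}$ with trivial coefficients. Since $\bb$ is semisimple, the free modules $X\otimes A$ are projective, and the usual homological algebra applies. In particular, $\Tor(A)$ can be computed from any projective resolution of $\un$, and $\Tor_1(A)=A^+/(A^+)^2$. If the augmentation factors through a direct factor $A_1$ of the algebra $A$, then $\Tor(A)\to\Tor(A_1)$ is an isomorphism.

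Suppose now that $\bb$ is symmetric. Then $\Tor(A\otimes A')=\Tor(A)\otimes\Tor(A')$. If $A$ is commutative, its product makes $\Tor(A)$ a graded commutative algebra.

In a commutative algebra in $\Ver_p$, the ideal generated by the summands $L_n$ with $n\geq2$ is nilpotent by \eqref{eq-sym}. So such an algebra is a finite product of algebras with a nilpotent maximal ideal and residue algebra $\un$. Applying $F$, we see that a commutative augmented algebra $A$ in a symmetric fusion category is, for large $n$, the direct product of $(A^+)^n$ and its annihilator. The latter is the \emph{local factor} of~$A$. It carries the augmentation, and its augmentation ideal is nilpotent.

\subsection{Hopf subalgebras}
We need the following form of the Nichols--Zoeller theorem.

\begin{lem}\label{lem-NZ}
Let $K$ be a Hopf subalgebra of a Hopf algebra $H$ in $\bb$. Then $H$ is a projective right $K$-module and
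$$\FP(H/HK^+)=\FP(H)/\FP(K).$$
If $\un$ is a projective right $H$-module, then it is a projective right $K$-module. The same statements hold on the left.
\end{lem}
\begin{proof}
The categories $\bb_H$ and $\bb_K$ of right modules are finite tensor categories, and restriction is a tensor functor. Every $K$-module $M$ is a quotient of $M\otimes K\subset M\otimes H$, so this functor is surjective. By \cite[Theorems 6.1.16 and 6.2.1]{EGNO}, a surjective tensor functor between finite tensor categories preserves projective objects, and sends the regular element $\sum_M\FP(M)[P(M)]$ to a multiple of the regular element. Here $M$ runs over the simple objects and $P(M)$ is the projective cover.

Since $\Hom_H(i\otimes H,M)=\Hom_\bb(i,M)$, the regular element of $\bb_H$ is $\sum_{i}\FP(i)[i\otimes H]$. Thus
$$\sum_{i\in I}\FP(i)[i\otimes H]=\lambda\sum_{i\in I}\FP(i)[i\otimes K]$$
as real combinations of projective $K$-modules. Taking Frobenius--Perron dimensions gives $\lambda=\FP(H)/\FP(K)$. Doing so after applying $-\otimes_K\un$ gives $\lambda=\FP(H/HK^+)$. The left-hand version is symmetric.
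\end{proof}

\subsection{The coend}\label{sect-coend}
We refer to \cite[Section 3]{BV} for the facts in this paragraph. The coend $C=C_\bb=\bigoplus_{i\in I}i^*\otimes i$ is a Hopf algebra in $\bb$, with a natural coaction $\delta_X\co X\to X\otimes C$ on each object. As a coalgebra, it is the direct sum of the matrix coalgebras $i^*\otimes i$. Its product $m$ is determined by
\begin{equation}\label{eq-product}
\delta_{X\otimes Y}=(\id_{X\otimes Y}\otimes m)(\id_X\otimes c_{C,Y}\otimes\id_C)(\delta_X\otimes\delta_Y).
\end{equation}
The double braiding induces a Hopf pairing $\omega\co C\otimes C\to\un$. The coend $C_\aaa$ of a fusion subcategory $\aaa$ is a Hopf subalgebra of $C$.

Let $U$ be the Hopf algebra dual to $C$. It acts naturally on the right on every object of $\bb$. As an algebra, $U$ is the product of the internal endomorphism algebras $U_i$ of the objects $i\in I$, and its counit is the projection onto $U_\un=\un$. Hence $\un$ is projective over $U$. By Lemma~\ref{lem-NZ},
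\begin{equation}\label{eq-proj}
\text{$\un$ is projective, on both sides, over every Hopf subalgebra of $U$.}
\end{equation}
Since $i$ is simple, $U_i$ is simple as a left and as a right module over itself in $\bb$.

Fix an object $Y$ of $\bb$ and a fusion subcategory $\aaa$. Let $\mathcal{N}^n(\aaa;Y)$ be the space of natural endomorphisms of the functor $(X_1,\dots,X_n)\mapsto X_1\otimes\dots\otimes X_n\otimes Y$ on $\aaa^n$. These spaces form a cosimplicial vector space. The first coface adds an identity strand on the left, and the inner cofaces replace an argument by a tensor product. The last coface adds an identity strand $X_{n+1}$ on the right and conjugates by $c_{Y,X_{n+1}}$. The codegeneracies set an argument equal to $\un$.

The universal property of the coend gives $\Hom(C_\aaa^{\otimes n}\otimes Y,Y)\simeq\mathcal{N}^n(\aaa;Y)$. Explicitly, one applies $\delta_{X_1}\otimes\dots\otimes\delta_{X_n}$, moves the factors $C_\aaa$ to the right of the $X_j$ by the braidings $c_{C,X_j}$, and then applies the given morphism. Under this isomorphism, the inner cofaces are induced by $m$, by \eqref{eq-product}. The outer ones are induced by the counit, by naturality of the braiding. So we obtain the bar complex, and exactness of $\Hom$ yields
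\begin{equation}\label{eq-bar}
H^n\mathcal{N}(\aaa;Y)\simeq\Hom\bigl(\Tor_n(C_\aaa)\otimes Y,Y\bigr),
\end{equation}
compatibly with inclusions of subcategories.

\subsection{Obstructions}\label{sect-obs}
Let $G$ be a tensor functor between fusion categories over $\kk$. The natural endomorphisms of $G(X_1)\otimes\dots\otimes G(X_n)$, for $n\geq 0$, form a cosimplicial vector space. Its normalized complex is the \emph{Davydov--Yetter complex} of $G$ \cite{Da,Ye}. We write $d$ for the differential.

The braiding makes the $s$-fold tensor product a tensor functor $\mu_s\co\bb^{\boxtimes s}\to\bb$. For $s=2$, the tensor structure is
$$\id_X\otimes c_{Y,X'}\otimes\id_{Y'}\co X\otimes Y\otimes X'\otimes Y'\to X\otimes X'\otimes Y\otimes Y'.$$
Let $D_s(\bb)$ be the Davydov--Yetter complex of $\mu_s$. There are chain maps $\partial_0,\dots,\partial_{s+1}$ from $D_s(\bb)$ to $D_{s+1}(\bb)$. The maps $\partial_0$ and $\partial_{s+1}$ extend a cochain by the identity on a new first or last factor of $\bb^{\boxtimes(s+1)}$. For $1\leq j\leq s$, the map $\partial_j$ is the pullback along the functor which multiplies the factors $j$ and $j+1$. Set $\partial=\sum_j(-1)^j\partial_j$. For a fusion subcategory $\aaa$, the restriction $D_s(\bb)\to D_s(\aaa)$ is surjective and commutes with $\partial$. We denote its kernel by $D_s(\bb,\aaa)$.

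Let $R'\to R$ be a surjection of test rings whose kernel $N$ is killed by $\fm_{R'}$. Suppose given a deformation of $\bb$ over $R$ and a deformation of $\aaa$ over $R'$ which induce the same deformation of $\aaa$ over $R$. A \emph{solution} is a deformation of $\bb$ over $R'$ inducing both of them.

\begin{lem}\label{lem-obs}
\begin{enumerate}
\labela
\item These data determine a class $[\alpha]\in H^4D_1(\bb,\aaa)\otimes N$, compatible with passing to quotients of $N$. The image of $\partial[\alpha]$ in $H^4D_2(\bb)\otimes N$ is zero.
\item If $[\alpha]=0$, there is a class $[\beta]\in H^3D_2(\bb,\aaa)\otimes N$ with the following properties. The image of $\partial[\beta]$ in $H^3D_3(\bb)\otimes N$ is zero, and a solution exists if $[\beta]\in\partial H^3D_1(\bb,\aaa)\otimes N$.
\item In a first order deformation of $\bb$ which is trivial on $\aaa$, the associator is multiplied by $1+t\varphi$, where $\varphi$ is a $3$-cocycle of $D_1(\bb,\aaa)$ and $\partial[\varphi]=0$. If $[\varphi]=0$, a gauge transformation trivial on $\aaa$ makes $\varphi=0$.
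\end{enumerate}
\end{lem}
\begin{proof}
We recall the standard calculus of defects (see \cite{Ye} and \cite[Section~9]{ENO}). Let $G\co\cc\to\cc'$ be a tensor functor between fusion categories over $R$. Lift the two associators and the tensor structure of $G$ to $R'$, arbitrarily except that they remain identities when an argument is $\un$. The pentagons and the coherence hexagon of $G$ then commute up to cochains $\alpha(\cc)$, $\alpha(\cc')$ and $\beta(G)$ with coefficients in $N$. Since $N^2=0$, defects add when diagrams are pasted. With suitable orientations, this gives
\begin{gather}
d\alpha(\cc)=0,\qquad d\beta(G)=G^*\alpha(\cc')-G_*\alpha(\cc),\label{eq-defect}\\
\beta(G'G)=G'_*\beta(G)+G^*\beta(G').\label{eq-composite}
\end{gather}
The identities \eqref{eq-defect} express that the faces of the three-dimensional associahedron and multiplihedron form spheres. Changing the three lifts by cochains $\varphi$, $\varphi'$, $\eta$ changes $\alpha(\cc)$ by $d\varphi$, and $\beta(G)$ by $G^*\varphi'-G_*\varphi+d\eta$.

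Apply this to $G=\mu_2$. Choose a lift $a'$ of the associator of $\bb_R$ and a lift of the tensor structure of $\mu_2$ which agree on $\aaa$ with those of the given deformation over~$R'$. On the source of $\mu_2$, use $a'\boxtimes a'$. The defects $\alpha$ and $\beta$ vanish on $\aaa$, and \eqref{eq-defect} reads $d\alpha=0$ and $d\beta=-\partial\alpha$. A change of lifts by cochains $\varphi$, $\eta$ vanishing on $\aaa$ adds $d\varphi$ to $\alpha$, and adds $d\eta-\partial\varphi$ to $\beta$. This proves (a). It also proves (c), since a gauge transformation changes $\varphi$ by a coboundary.

If $[\alpha]=0$, choose $a'$ so that $\alpha=0$. Then $\beta$ is a cocycle. By \eqref{eq-composite}, the defects of $\mu_2(\mu_2\boxtimes\id)$ and $\mu_2(\id\boxtimes\mu_2)$ are $\partial_3\beta+\partial_1\beta$ and $\partial_0\beta+\partial_2\beta$. Over $R$, the associator is a tensor isomorphism between these two functors. So, after transport by $a'$, their lifted tensor structures differ by a cochain with coefficients in $N$. Hence $\partial\beta$ is a coboundary.

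Suppose finally that $[\beta]\in\partial H^3D_1(\bb,\aaa)\otimes N$. We can then change the lifts so that $\alpha=\beta=0$, and $\mu_2$ becomes a tensor functor over $R'$. Its restrictions to the two factors are the identity functor, with tensor structures that are trivial modulo $N$ and on $\aaa$. Precomposing with their inverses, we may assume that both restrictions are the identity tensor functor. By Joyal and Street \cite[Section 5]{JS}, any tensor functor with this property defines a braiding, namely
$$Y\otimes X=\mu_2(\un\boxtimes Y)\otimes\mu_2(X\boxtimes\un)\simeq\mu_2(X\boxtimes Y)\simeq\mu_2(X\boxtimes\un)\otimes\mu_2(\un\boxtimes Y)=X\otimes Y.$$
It agrees with the given braidings modulo $N$ and on $\aaa$, so we have a solution.
\end{proof}

\subsection{The double twist}\label{sect-twist}
Consider a deformation of $\bb$ over a test ring $R$. The Drinfeld isomorphism $u_X\co X\to X^{**}$ satisfies $u_X\otimes u_Y=u_{X\otimes Y}\gamma_{X,Y}$ (see \cite[Sections 8.9 and 8.10]{EGNO}). Let $\bar u$ be the Drinfeld isomorphism of the reverse braiding, and set $z=\bar u^{-1}u$. This is a natural automorphism of the identity functor, and
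\begin{equation}\label{eq-z}
z_X\otimes z_Y=z_{X\otimes Y}\,\gamma_{X,Y}^2.
\end{equation}
For $i\in I$, we view $z_i$ as a unit of $R$. These scalars are compatible with change of test ring, and they equal $1$ when the braiding is symmetric. The next lemma is Vafa's theorem, proved by the determinant method of \cite{Et1}.

\begin{lem}\label{lem-vafa}
Each $z_i$ has finite order in $R^\times$.
\end{lem}
\begin{proof}
Let $g$ be an additive map from the fusion ring to a real vector space such that $g(xy)=\FP(x)g(y)+\FP(y)g(x)$. Then $g=0$. Indeed, extend $g$ linearly over $\mathbb{R}$ and take $y=\sum_i\FP(i)[i]$, which satisfies $xy=\FP(x)y$.

For an automorphism $f$ of an object $X$, set
$$\Delta(f)=\sum_{i\in I}\FP(i)\otimes\det\bigl(f\mid\Hom(i,X)\bigr)\in\mathbb{R}\otimes_{\mathbb{Z}}R^\times.$$
The function $\Delta$ is invariant under conjugation, and additive for compositions and direct sums. Moreover $\Delta(f\otimes\id_Y)=\Delta(\id_Y\otimes f)=\FP(Y)\Delta(f)$. By the hexagon axioms, $\gamma_{X\otimes Y,Z}$ is the product of a conjugate of $\gamma_{X,Z}\otimes\id_Y$ with $\id_X\otimes\gamma_{Y,Z}$. So the first paragraph applies to $X\mapsto\Delta(\gamma_{X,Z})$, which therefore vanishes. By \eqref{eq-z}, it then applies to $X\mapsto\Delta(z_X)$. Thus $\FP(i)\otimes z_i=0$, which means that $z_i$ has finite order.
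\end{proof}

\section{Proofs}\label{sec-proofs}
In Sections~\ref{sect-local} and~\ref{sect-proof-center}, we compare the coend of $\bb$ with that of its M\"uger center and prove Theorem~\ref{thm-center}. Sections~\ref{sect-koszul}--\ref{sect-count} deal with symmetric fusion categories in characteristic $p\geq5$. Theorem~\ref{thm-lift} is proved in Section~\ref{sect-proof-lift}, and the remaining statements in Sections~\ref{sect-proof-finite} and~\ref{sect-proof-cor}.

\subsection{The coend near its counit}\label{sect-local}
Let $\ee$ be the M\"uger center of $\bb$. Set $C=C_\bb$ and $K=C_\ee$.

\begin{lem}\label{lem-local}
The inclusion $K\subset C$ induces an isomorphism $\Tor(K)\simeq\Tor(C)$.
\end{lem}
\begin{proof}
The subalgebra $K$ is central in $C$. This follows from \eqref{eq-product} and the naturality of $\delta$ with respect to $c_{X,Y}$, for $X$ transparent.

We first identify $C/CK^+$ (compare \cite{Sh}). The pairing $\omega$ gives a Hopf algebra morphism $C\to U$, which kills $K^+$. Let $Q$ be its image. The action of $C$ on an object $X$ through $U$ is given by the double braiding. So $Q^+$ acts by zero on $i\in I$ exactly when $i$ is transparent. As each $U_i$ is a simple module, the left ideal $UQ^+$ is the sum of the $U_i$ with $i\notin\ee$. Hence $\FP(U/UQ^+)=\FP(K)$. Applying Lemma~\ref{lem-NZ} to $Q\subset U$ and to $K\subset C$, we get
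$$\FP(Q)=\FP(C)/\FP(K)=\FP(C/CK^+).$$
So the epimorphism $C/CK^+\to Q$ is an isomorphism.

By \eqref{eq-proj}, the counit of $Q$ has a left $Q$-linear section $\ell$ and a right $Q$-linear section~$\ell'$. They coincide, since $\ell=\ell'\ell=\ell'$ in the algebra $\Hom(\un,Q)$. Thus $\ell$ is a central idempotent of $Q$ with $\ell Q\simeq\un$.

Let $K_0=e_0K$ be the local factor of $K$, and $\fn$ be its nilpotent augmentation ideal. Then $C_0=e_0C$ is a direct factor of $C$, the ideal $\fn C_0$ is nilpotent, and $C_0/\fn C_0=Q$. Lift $\ell$ to an idempotent $e\in\Hom(\un,C_0)$. The $K_0$-modules $eC_0(e_0-e)$ and $(e_0-e)C_0e$ vanish modulo $\fn$, so they vanish. Hence $eC$ is a direct factor of the algebra $C$, and it carries the counit.

Now $eC/\fn eC\simeq\un$, so the algebra morphism $K_0\to eC$ is an epimorphism. By Lemma~\ref{lem-NZ}, $eC$ is projective over $K_0$, so this epimorphism splits as a morphism of modules. Its kernel then vanishes modulo $\fn$, and is zero. Therefore
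$$\Tor(K)\simeq\Tor(K_0)\simeq\Tor(eC)\simeq\Tor(C),$$
and the composite is induced by the inclusion.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm-center}}\label{sect-proof-center}
By Lemma~\ref{lem-local} and \eqref{eq-bar}, the restriction
\begin{equation}\label{eq-qiso}
\mathcal{N}(\bb;Y)\to\mathcal{N}(\ee;Y)
\end{equation}
is a quasi-isomorphism for every object $Y$ of $\bb$. For $Y=\un$, this says that $D_1(\bb,\ee)$ is acyclic.

We claim that $D_2(\bb,\ee)$ is acyclic as well. For fusion subcategories $\aaa$ and $\aaa'$, let $\mathcal{N}^{a,b}(\aaa,\aaa')$ be the space of natural endomorphisms of
$$X_1\otimes\dots\otimes X_a\otimes Y_1\otimes\dots\otimes Y_b\qquad(X_j\in\aaa,\ Y_j\in\aaa').$$
This is a bicosimplicial vector space. In the first direction, it is a product of the cosimplicial spaces $\mathcal{N}(\aaa;Y_1\otimes\dots\otimes Y_b)$, over simple $Y_1,\dots,Y_b$. In the second direction, we use the same construction for $\bb$ with the opposite tensor product. Thus a new first strand $Y_0$ is added on the left and moved into place by $c_{Y_0,X_1\otimes\dots\otimes X_a}$. The two structures commute by the naturality of $c$ and the hexagon axioms.

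The tensor structure of $\mu_2$ identifies the diagonal of $\mathcal{N}(\aaa,\aaa)$ with the cosimplicial space defining $D_2(\aaa)$. By \eqref{eq-qiso} and its analogue for the opposite tensor product, the restrictions
$$\mathcal{N}(\bb,\bb)\to\mathcal{N}(\ee,\bb)\to\mathcal{N}(\ee,\ee)$$
are quasi-isomorphisms on total complexes. The claim follows from the Eilenberg--Zilber theorem.

Now Lemma~\ref{lem-obs}, applied to the surjections $R/\fm_R^{n+1}\to R/\fm_R^n$, shows that every deformation of $\ee$ over $R$ extends to $\bb$. For uniqueness we use the following lemma.

\begin{lem}\label{lem-first-rel}
A first order deformation of $\bb$ which is trivial on $\ee$ is made trivial by a gauge transformation which is trivial on $\ee$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-obs}(c), we may assume that the associator is undeformed. Write the braiding as $(1+tr_{X,Y})c_{Y,X}$, with $r\in\mathcal{N}^{1,1}(\bb,\bb)$. The two hexagon axioms say that $r$ is a $1$-cocycle in each direction. In each direction, the differential from degree~$0$ is zero, so a $1$-cocycle is determined by its restriction to $\ee$. Since $r$ vanishes on $\ee\times\ee$, it vanishes on $\bb\times\ee$, and then on $\bb\times\bb$.
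\end{proof}

Suppose that two extensions of a deformation of $\ee$ agree modulo $\fm_R^n$. Modulo $\fm_R^{n+1}$, their difference is a first order deformation, trivial on $\ee$, with coefficients in $\fm_R^n/\fm_R^{n+1}$. By Lemma~\ref{lem-first-rel}, it is removed by a gauge transformation which is trivial on $\ee$ and modulo $\fm_R^n$. The product of these gauge transformations converges. This proves Theorem~\ref{thm-center}.

\subsection{Homology of symmetric algebras}\label{sect-koszul}
Until the end of Section~\ref{sect-count}, we assume that $p\geq5$ and that $\ee$ is a symmetric fusion category over $\kk$.

For $M\in\Ver_p$, let $M_0=\Hom(\un,M)$, which we also view as a subobject of $M$. Let $S(M)$ be the quotient of $\Sym M$ by the $p$-th powers of the elements of $M_0$. This is a graded Hopf algebra in which $M$ is primitive. We have $S(M\oplus M')=S(M)\otimes S(M')$, and $S(L_n)=\bigoplus_{j\leq p-n}\Sym^jL_n$ for all $n$. The grading of a symmetric algebra induces a second grading on its homology, which we call the \emph{weight}. The word \emph{degree} refers to the homological degree.

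We need the following low degree part of the computation in \cite[Section 5]{Et2}. We denote by $J^{(1)}$ the Frobenius twist of a vector space $J$.

\begin{lem}\label{lem-tor}
\begin{enumerate}
\labela
\item Let $M\in\Ver_p$. Then $\Tor_1(S(M))=M$ and $\Tor_2(S(M))=\Lambda^2M\oplus Y_2$, where $Y_2$ has weight $p$, comes from $S(M_0)$, and is isomorphic to $M_0$. The part of $\Tor_3(S(M))$ of weight $>p$ is $M\otimes Y_2$.
\item Let $M\in\ee$ be invariantless. For $j=3,4$, let $Y_j(M)$ be the part of weight~$p$ of $\Tor_j=\Tor_j(\Sym M)$. Then
\begin{gather*}
\Tor_1=M,\qquad\Tor_2=\Lambda^2M,\qquad\Tor_3=\Lambda^3M\oplus Y_3(M),\\
\Tor_4=\Lambda^4M\oplus Y_4(M)\oplus\bigl(M\otimes Y_3(M)\bigr),
\end{gather*}
and the part of $\Tor_5$ of weight $>p$ is $\bigl(M\otimes Y_4(M)\bigr)\oplus\bigl(\Lambda^2M\otimes Y_3(M)\bigr)$.
\item In {\rm (b)}, $FY_3(M)$ is a sum of copies of $L_{p-1}$, and $FY_4(M)\simeq\Hom(L_3,FM)^{(1)}\otimes\un$, naturally in the object $FM$ of $\Ver_p$.
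\end{enumerate}
In these formulas, $M$ has weight $1$, and exterior powers and tensor products are embedded by the product of $\Tor$.
\end{lem}
\begin{proof}
Consider the Koszul complex $\mathsf{K}=S(L_n)\otimes\Lambda^{\leq n}L_n$. It is a differential graded algebra concentrated in weights $0,\dots,p$. In weight $w$ with $0<w<p$ it is acyclic, because the de Rham differential is a homotopy between $0$ and multiplication by~$w$. In weight $p$ it has the single term
$$y_n=\Sym^{p-n}L_n\otimes\Lambda^nL_n\simeq L_{p-1}^{\otimes(n-1)},$$
placed in degree $n$. So the cone of the multiplication $\mathsf{K}\otimes y_n\to\mathsf{K}$ has homology only in degrees $0$ and $2n+1$. This cone is a complex of free $S(L_n)$-modules whose differential vanishes modulo the augmentation ideal. Hence it agrees with the minimal resolution of $\un$ in degrees $\leq 2n+1$. It is also a differential graded $\mathsf{K}$-module. It follows that, in degrees $\leq2n+1$, the algebra $\Tor(S(L_n))$ is free over $\Lambda^{\leq n}L_n$ on $\un$ and on a copy of $y_n$ of degree $n+1$ and weight $p$.

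Assertions (a) and (b) now follow from the K\"unneth formula, after applying $F$ in case (b). We also see that the part of weight $p$ and degree $j\leq4$ has one summand $y_{j-1}$ for each summand $L_{j-1}$. In particular, on the invariantless objects of $\Ver_p$, the functor $Y_4$ is additive, sends $L_3$ to $\un$, and kills the other simple objects. A scalar $\lambda$ acts on it by $\lambda^p$. This proves (c).
\end{proof}

Let $\fa$ be a Lie subalgebra of the primitive part of a Hopf algebra in $\ee$ or in $\Ver_p$. We write $\langle\fa\rangle$ for the subalgebra it generates. This is a Hopf subalgebra, filtered by word length.

\begin{lem}\label{lem-pbw}
For $M\in\Ver_p$, the primitive part of $S(M)$ is $M$. If $\fa\in\Ver_p$ is as above and $\fa_0$ is stable under $p$-th powers, then $\gr\langle\fa\rangle=S(\fa)$.
\end{lem}
\begin{proof}
On $\Sym^jL_n$, the component of bidegree $(1,j-1)$ of the coproduct, followed by the product, is multiplication by $j$. Since $S(L_n)$ is concentrated in weights $<p$, its primitive part is $L_n$. The primitive part of a tensor product of Hopf algebras is the sum of the primitive parts, which gives the first assertion. Next, $S(\fa)\to\gr\langle\fa\rangle$ is an epimorphism of graded Hopf algebras which is injective in weight $1$. The lowest non-zero component of its kernel would be primitive, so the kernel is zero.
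\end{proof}

The filtration of the bar complex of $\langle\fa\rangle$ gives a spectral sequence
\begin{equation}\label{eq-ss}
E^1=\Tor(\gr\langle\fa\rangle)\Longrightarrow\Tor(\langle\fa\rangle).
\end{equation}
Its differential $d^r$ lowers the degree by $1$ and the weight by $r$. The classes in $\Lambda^j\fa$ are represented by antisymmetric tensors. So on $\Lambda^2\fa$ and $\Lambda^3\fa$, the differential $d^1$ is, up to sign, the Chevalley--Eilenberg differential.

\subsection{The coend of a symmetric fusion category}\label{sect-structure}
Let $C=C_\ee$. This is a commutative Hopf algebra. Let $U$ be its dual, $\fg$ be the primitive part of $U$, and
$$\fs=[\fg,\fg],\qquad V=\fs^*.$$
The Lie algebra $\fg$ acts on every object of $\ee$. It acts on tensor products by the Leibniz rule, and every morphism of $\ee$ commutes with this action. Applied to the action morphism $X\otimes\fg\to X$ itself, this gives $(v\cdot x)\cdot y=(v\cdot y)\cdot x+v\cdot(x\cdot y)$. Since $U$ acts faithfully on $\bigoplus_{i\in I}i$, we get $x\cdot y=[x,y]$. So $\fg$ acts on itself by the adjoint action.

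Let $\ttt$ be the fusion subcategory of the objects of $\ee$ on which $\fs$ acts by zero. The next lemma separates the ordinary part of $C$ from the rest. For related decompositions of linearly reductive group schemes in $\Ver_p$, see \cite{CEO}.

\begin{lem}\label{lem-structure}
\begin{enumerate}
\labela
\item The object $\fs$ is invariantless, and $\fg/\fs$ is ordinary.
\item Let $O$ and $O_\ttt$ be the local factors of $C$ and $C_\ttt$. The natural morphism $O_\ttt\to O$ extends to an isomorphism of augmented algebras $O_\ttt\otimes\Sym V\simeq O$.
\item The object $C_\ttt$ is ordinary, and $\ttt$ is classical.
\end{enumerate}
\end{lem}
\begin{proof}
Let us prove (a). Put $\fa=F\fg$. The $p$-th power of an element of $\fa_0$ is primitive in $FU$, so $\gr\langle\fa\rangle=S(\fa)$. By \eqref{eq-proj}, the spectral sequence \eqref{eq-ss} converges to zero in positive degrees.

By Lemma~\ref{lem-tor}(a), the only differential which can reach $Y_2$ is $d^1\co\fa\otimes Y_2\to Y_2$. It vanishes on the summands other than $\un$. On $\fa_0\otimes Y_2$, it is induced by the corresponding differential for $\langle\fa_0\rangle$. Now $\langle\fa_0\rangle$ is the restricted enveloping algebra of the ordinary restricted Lie algebra $\fa_0$. It is semisimple, by Lemma~\ref{lem-NZ} applied to $\langle\fa_0\rangle\subset FU$. By Hochschild's theorem \cite{Ho}, $\fa_0$ is then a torus, so $\langle\fa_0\rangle$ is a tensor product of algebras $\kk[h]/(h^p-h)$ with $h\in\fa_0$. For such an algebra, $d^r=0$ for $1\leq r<p-1$.

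Thus no differential reaches $Y_2$. As nothing survives in degrees $1$ and $2$, the differential $d^{p-1}\co Y_2\to\fa/[\fa,\fa]$ is an isomorphism. So $F(\fg/\fs)\simeq\fa_0$, which proves~(a).

Let us prove (b). By (a) and Lemma~\ref{lem-pbw}, $\gr\langle\fs\rangle=\Sym\fs$. Let $B=\langle\fs\rangle^*$, a quotient Hopf algebra of $C$. For the dual filtration, $\gr B=(\Sym\fs)^*$. This algebra is generated in weight $1$, because the primitive part of $\Sym\fs$ is $\fs$. In particular $B^+$ is nilpotent, and $C\to B$ factors through $O$. We have $O^+/(O^+)^2=\fg^*$. Embed $V$ in $O^+$ by choosing a section of $O^+\to\fg^*\to\fs^*$. Then the composite
\begin{equation}\label{eq-symB}
\Sym V\to O\to B
\end{equation}
is an epimorphism. It is an isomorphism, since both ends have the same length after applying $F$.

The group scheme $\Sigma=\Spec B$ in $\ee$ acts on $C$ by right translations. On the summand $i^*\otimes i$, it acts through the factor $i$. The invariants in $i$ form a subobject, which is $i$ if $i\in\ttt$ and $0$ otherwise. So $C^\Sigma=C_\ttt$. The idempotent defining $O$ is killed by derivations, hence is invariant. Thus $O$ is stable and $O^\Sigma=O_\ttt$. Let $\rho\co O\to O\otimes B$ be the coaction, and consider
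$$\Phi\co O\otimes\Sym V\to O\otimes B,\qquad x\otimes f\mapsto(x\otimes1)\rho(f).$$
Modulo the nilpotent ideal $O^+$, this is the isomorphism \eqref{eq-symB}. So $\Phi$ is an epimorphism between objects of the same length, hence an isomorphism.

Let $\Sigma$ act on the source of $\Phi$ through $O$ alone, and on $\Spec O\times\Sigma$ by $(g,\sigma)\cdot\tau=(g\tau,\tau^{-1}\sigma)$. Then $\Phi$ is equivariant, since $\rho(f)$ is the invariant function $f(g\sigma)$. The change of variables $(g,\sigma)\mapsto(g\sigma,\sigma)$ shows that the invariants in the target are $\rho(O)$. So $\Phi$ restricts to an isomorphism $O_\ttt\otimes\Sym V\to\rho(O)$, given by $x\otimes f\mapsto\rho(xf)$. Since $\rho$ is a monomorphism, this proves (b).

Let us prove (c). By (b), $O_\ttt^+/(O_\ttt^+)^2$ is isomorphic to $(\fg/\fs)^*$, which is ordinary. So $O_\ttt$ is generated by an ordinary object, and is ordinary. The local algebras of which the Hopf algebra $FC_\ttt$ is the product are all isomorphic, by translation. Hence $FC_\ttt$ is the algebra of functions on an ordinary finite group scheme $H$. For a simple object $i$ of $\ttt$, the object $i^*\otimes i\subset C_\ttt$ is ordinary, so $Fi$ is a super vector space. By Tannakian reconstruction \cite[8.19]{De1}, $\ttt\simeq\Rep(H,\epsilon)$. Finally, $H$ is linearly reductive because $\ttt$ is semisimple.
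\end{proof}

\subsection{Counting obstructions}\label{sect-count}
We keep the notation of Section~\ref{sect-structure}. For $n\geq1$, let $\Theta^{s,n}$ be the cohomology at the $s$-th place of the complex
$$0\to H^nD_1(\ee,\ttt)\xrightarrow{\ \partial\ }H^nD_2(\ee,\ttt)\xrightarrow{\ \partial\ }H^nD_3(\ee,\ttt)\to\cdots.$$

\begin{lem}\label{lem-theta}
The maps $H^nD_s(\ee,\ttt)\to H^nD_s(\ee)$ are injective, and
$$\Theta^{1,3}=0,\qquad\Theta^{2,3}=0,\qquad\Theta^{1,4}\simeq\Hom(Y_4(V),\un).$$
\end{lem}
\begin{proof}
Set $\hh=\Tor(C)$, $\hh_\ttt=\Tor(C_\ttt)$ and $\hh_V=\Tor(\Sym V)$. By Lemma~\ref{lem-structure}(b), $\hh=\hh_\ttt\otimes\hh_V$ as augmented graded algebras.

Since $\ee$ is symmetric, the argument leading to \eqref{eq-bar} identifies the cosimplicial space defining $D_s(\ee)$ with $\Hom(-,\un)$ applied to the bar complex of the algebra $C^{\otimes s}$. By the K\"unneth formula,
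$$H^nD_s(\ee)=\Hom\bigl((\hh^{\otimes s})_n,\un\bigr).$$
The maps $\partial_j$ are induced by the counit and the product of $C$, hence by the augmentation and the product of $\hh$. So $\partial$ is dual to the bar differential of the graded algebra~$\hh$. The same holds for $\ttt$.

As $\hh_\ttt$ is a retract of the augmented algebra $\hh$, the restrictions $H^nD_s(\ee)\to H^nD_s(\ttt)$ have sections commuting with $\partial$. This gives the injectivity, and shows that $\Theta^{s,n}$ is the space of morphisms to $\un$ from the part of internal degree $n$ of $\Tor_s(\hh)/\Tor_s(\hh_\ttt)$.

For $s=1$, this quotient is $\hh_V^+/(\hh_V^+)^2$. By Lemma~\ref{lem-tor}(b), its components of degrees $1,2,3,4$ are $V$, $0$, $Y_3(V)$, $Y_4(V)$. By Lemma~\ref{lem-tor}(c), $\Hom(Y_3(V),\un)=0$. This computes $\Theta^{1,3}$ and $\Theta^{1,4}$.

For $s=2$, the quotient is $\Tor_2(\hh_V)\oplus\bigl(\Tor_1(\hh_\ttt)\otimes\Tor_1(\hh_V)\bigr)$. In internal degree~$3$, the second summand is the tensor product of an ordinary object with $V$. So it has no non-zero morphism to $\un$. In the same degree, the first summand is the middle homology of
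$$V^{\otimes3}\to(\Lambda^2V\otimes V)\oplus(V\otimes\Lambda^2V)\to\Lambda^3V.$$
It vanishes, because $\Lambda^3V=V^{\otimes3}/(\Sym^2V\otimes V+V\otimes\Sym^2V)$. Hence $\Theta^{2,3}=0$.
\end{proof}

We have $C^+/(C^+)^2=C_\ttt^+/(C_\ttt^+)^2\oplus V$. Through the projection onto $V$, a morphism $r\co V\otimes V\to\un$ defines a morphism $C\otimes C\to\un$, that is, a natural endomorphism $r_{X,Y}$ of $X\otimes Y$. This endomorphism determines $r$.

\begin{lem}\label{lem-first-sym}
\begin{enumerate}
\labela
\item For $r\in\Hom(\Sym^2V,\un)$, the undeformed associator and the braiding $c(1+tr)$ form a first order deformation of $\ee$, trivial on $\ttt$. Its double braiding is $1+2tr$.
\item A symmetric first order deformation of $\ee$ which is trivial on $\ttt$ is made trivial by a gauge transformation which is trivial on $\ttt$.
\end{enumerate}
\end{lem}
\begin{proof}
Keep the associator undeformed, and let $r\co C\otimes C\to\un$ be arbitrary. The hexagon axioms for $c(1+tr)$ say that $r$ is a derivation at the counit in each variable. Equivalently, $r$ is a bilinear form on $C^+/(C^+)^2$. The two mixed components of this form vanish, since $C_\ttt$ is ordinary and $V$ is invariantless. So the deformations of this kind which are trivial on $\ttt$ correspond to the forms $r\co V\otimes V\to\un$. The double braiding is $1+t(r+r^{\mathrm{op}})$, where $r^{\mathrm{op}}$ is the transposed form. This proves (a).

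In (b), we may assume that the associator is undeformed, by Lemma~\ref{lem-obs}(c) and the vanishing of $\Theta^{1,3}$. Then $r$ is a skew form on $V$. Any form $\eta$ on $V$, being a derivation in each variable, is a $2$-cocycle of $D_1(\ee,\ttt)$. So the gauge transformation $1+t\eta$ fixes the associator. It changes $r$ by $\pm(\eta-\eta^{\mathrm{op}})$, and we take $\eta=\mp r/2$.
\end{proof}

The next lemma is the main point: there are at least as many quadratic forms as obstructions. The last step of its proof is Koszul's argument \cite{Ko} relating invariant $3$-forms to invariant quadratic forms.

\begin{lem}\label{lem-count}
$\dim\Hom(Y_4(V),\un)\leq\dim\Hom(\Sym^2V,\un)$.
\end{lem}
\begin{proof}
Let $M$ be invariantless, and let $Y$ be $Y_3(M)$ or $Y_4(M)$. By Lemma~\ref{lem-tor}(c), $Y^*\otimes Y$ is ordinary. As $\fs$ is invariantless, the action $\fs\to Y^*\otimes Y$ is zero. So $Y$ belongs to $\ttt$. We will show that
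\begin{equation}\label{eq-chain}
\begin{aligned}
\dim\Hom(Y_4(V),\un)&=\dim\Hom(\un,Y_4(\fs))\\
&\leq\dim\Hom(\Lambda^3\fs,\un)\leq\dim\Hom(\Sym^2\fs,\un).
\end{aligned}
\end{equation}
This suffices, since $\Sym^2V$ is dual to $\Sym^2\fs$ and $\ee$ is semisimple.

Firstly, we prove the equality. The quotient of $FC$ by the ideal generated by its summands $L_n$ with $n\geq2$ is the algebra $\kk[G_0]$ of functions on an ordinary group scheme~$G_0$. This group scheme acts on the tensor functor $F$. The morphism $FC_\ttt\to\kk[G_0]$ is injective. Indeed, by Lemma~\ref{lem-structure}(b), an element of its kernel has zero component in $FO$. The kernel is stable under translations, so the other local components vanish too. It follows that, for $X\in\ttt$,
$$\Hom_\ee(\un,X)=\Hom(\un,FX)^{G_0},$$
since both sides are the coinvariants of $FC_\ttt$.

Now $G_0$ acts on $FY_4(M)=Y_4(FM)$ through its homomorphism to the algebraic group $\Aut(FM)$, a product of general linear groups. This group is reduced, so the natural isomorphism of Lemma~\ref{lem-tor}(c) is an isomorphism of rational representations. Put $J=\Hom(L_3,FV)$. As representations of $G_0$, we obtain
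$$FY_4(V)^*\simeq(J^{(1)})^*\simeq(J^*)^{(1)}\simeq FY_4(\fs).$$
Taking invariants gives the equality in \eqref{eq-chain}.

Secondly, consider the spectral sequence \eqref{eq-ss} for $\fs$, in $\ee$. Its first page is $\Tor(\Sym\fs)$, described in Lemma~\ref{lem-tor}(b). By \eqref{eq-proj}, it converges to zero in positive degrees. In degree $1$, this says that $\fs=[\fs,\fs]$. We deduce that
\begin{equation}\label{eq-noinv}
\Hom(\fs,Z)=0=\Hom(\Lambda^2\fs,Z)\qquad\text{for all }Z\in\ttt.
\end{equation}
Indeed, every morphism commutes with the action of $\fs$, which is zero on $Z$. So a morphism $\fs\to Z$ kills $[\fs,\fs]$. Likewise, a skew form $b$ with values in $Z$ satisfies
$$b([x,y],w)=b(x,[y,w])=-b([y,w],x).$$
Using this three times gives $2b([x,y],w)=0$, so $b=0$.

Apply the exact functor $\Hom(\un,-)$ to the spectral sequence. A differential reaching $\Hom(\un,Y_4(\fs))$ starts in degree $5$ and weight $>p$, that is, from a subquotient of
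$$\Hom\bigl(\un,\fs\otimes Y_4(\fs)\bigr)\oplus\Hom\bigl(\un,\Lambda^2\fs\otimes Y_3(\fs)\bigr).$$
This space is zero, by \eqref{eq-noinv} and semisimplicity. The only term of degree $3$ and weight $<p$ is $\Lambda^3\fs$. Therefore $d^{p-3}$ embeds $\Hom(\un,Y_4(\fs))$ into a subquotient of $\Hom(\un,\Lambda^3\fs)$. This gives the first inequality in \eqref{eq-chain}.

Thirdly, we claim that the Chevalley--Eilenberg sequence
\begin{equation}\label{eq-CE}
\Lambda^3\fs\to\Lambda^2\fs\to\fs\to0
\end{equation}
is exact. Its homology at $\Lambda^2\fs$ is the part of degree $2$ of $E^2$, which can only be killed by $Y_3(\fs)$. So this homology belongs to $\ttt$. It is also a direct summand of $\Lambda^2\fs$, hence it is zero by \eqref{eq-noinv}.

Let $\theta\co\Lambda^3\fs\to\un$ be a morphism. It is an invariant form. Adding the four identities which express its invariance under $x$, $y$, $v$ and $w$, and dividing by $2$, we get
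$$\theta([x,y],v,w)+\theta([y,v],x,w)+\theta([v,x],y,w)=0.$$
So $\theta$, viewed as a morphism $\Lambda^2\fs\to\fs^*$, kills the image of $\Lambda^3\fs$. By the exactness of \eqref{eq-CE}, there is a unique $b\co\fs\otimes\fs\to\un$ such that $\theta(x,y,w)=b([x,y],w)$. By \eqref{eq-noinv}, $b$ is symmetric. The linear map $\theta\mapsto b$ is injective, which gives the second inequality in \eqref{eq-chain}.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm-lift}}\label{sect-proof-lift}
By Theorem~\ref{thm-center}, it suffices to lift the M\"uger center $\ee$ of $\bb$. If $p\leq3$, then $\ee$ is classical and lifts to $W$ (Section~\ref{sect-sym}). Assume $p\geq5$, and fix a deformation over $W$ of the classical subcategory $\ttt$ of Section~\ref{sect-structure}.

Consider the deformations of $\ee$ whose restriction to $\ttt$ is obtained from the fixed one by extension of scalars. They are the solutions of finitely many polynomial equations over $W$, with prescribed reduction. So there is a universal such deformation, over a test ring $A$. (We do not divide by gauge transformations.) Let $n$ be the dimension of the cotangent space $\fm_A/(\fm_A^2+pA)$, and write
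$$A=P/\mathfrak{b},\qquad P=W[[x_1,\dots,x_n]],\qquad\mathfrak{b}\subset\fm_P^2+pP.$$
Set $e=\dim\Theta^{1,4}$.

Firstly, the ideal $\mathfrak{b}$ is generated by $e$ elements. To see this, apply Lemma~\ref{lem-obs} to the universal deformation and to the surjection $R'=P/\fm_P\mathfrak{b}\to A$, whose kernel is $N=\mathfrak{b}/\fm_P\mathfrak{b}$. By the injectivity in Lemma~\ref{lem-theta}, the class $[\alpha]$ lies in $\Theta^{1,4}\otimes N$. So it lies in $\Theta^{1,4}\otimes N_0$ for some subspace $N_0$ of $N$ of dimension at most $e$. For the surjection $R'/N_0\to A$, the class $[\alpha]$ vanishes. By the same injectivity, the class $[\beta]$ satisfies $\partial[\beta]=0$. Since $\Theta^{2,3}=0$, a solution exists. By universality, $R'/N_0\to A$ has a section as a morphism of $W$-algebras. This section induces an isomorphism on cotangent spaces, so it is surjective. Hence $N_0=N$, and we conclude by Nakayama's lemma. In particular, the Krull dimension of $A$ satisfies
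$$\dim A\geq 1+n-e.$$

Secondly, consider the scalars $z_i\in A$ of the universal deformation. Since $\ee$ is symmetric, $z_i-1\in\fm_A$. Let $q$ be the dimension of the span of these elements in the cotangent space. By Lemma~\ref{lem-first-sym}(a), $\Hom(\Sym^2V,\un)$ embeds in the dual of the cotangent space. Suppose that $r\in\Hom(\Sym^2V,\un)$ annihilates all the $z_i-1$. Then $z=\id$ in the corresponding first order deformation, and \eqref{eq-z} gives $1+4tr=1$, so $r=0$. Therefore, by Lemmas~\ref{lem-count} and~\ref{lem-theta},
$$q\geq\dim\Hom(\Sym^2V,\un)\geq e.$$

Finally, choose $f_1,\dots,f_{n-q}\in\fm_A$ which, together with the $z_i-1$, span the cotangent space. Then
$$\dim A/(f_1,\dots,f_{n-q})\geq 1+n-e-(n-q)\geq1.$$
Let $R$ be a quotient of this ring which is a domain of dimension at least $1$. It is topologically generated over $W$ by the $z_i-1$. By Lemma~\ref{lem-vafa}, the $z_i$ are roots of unity. They are congruent to $1$ modulo $\fm_R$, so their orders are powers of $p$. Since $R$ is a domain, they generate a cyclic group, of order $p^a$ say. Thus $R$ is a quotient of the discrete valuation ring $W[\zeta]$, where $\zeta$ is a primitive $p^a$-th root of unity in characteristic zero. As $\dim R\geq1$, we have $R=W[\zeta]$. The morphism $A\to R$ gives a deformation of $\ee$ over $W[\zeta]$. This proves Theorem~\ref{thm-lift}.

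\subsection{Proof of Theorem~\ref*{thm-finite}}\label{sect-proof-finite}
To a braided fusion category $\bb$ over $\kk$ we have attached subcategories $\ttt\subset\ee\subset\bb$, where $\ee$ is the M\"uger center and $\ttt$ is classical. If $p\leq 3$, we put $\ttt=\ee$. Fix the fusion ring of $\bb$. There are finitely many possibilities for the fusion subrings of $\ttt$ and $\ee$, and then for $\ttt$ itself, by Section~\ref{sect-sym}.

We now use the open orbit argument of \cite{ENO} in relative form. Fix a braided fusion category $\aaa$ and a fusion ring containing that of $\aaa$. The associators and braidings for the larger ring which extend those of $\aaa$ form a scheme $\mathcal{X}$ of finite type over $\kk$. The changes of bases which are trivial on $\aaa$ and on the unit form a product of general linear groups, which acts on $\mathcal{X}$. Suppose that, at a point $x$, every tangent vector comes from the Lie algebra of this group. Then the dimension of the tangent space at $x$ is at most that of the orbit of $x$. So $\mathcal{X}$ is smooth at $x$ and this orbit is open. Since $\mathcal{X}$ is Noetherian, such points form finitely many orbits. The same argument applies to the closed subscheme of symmetric structures.

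For $p\geq 5$, take $\aaa=\ttt$ and symmetric structures. By Lemma~\ref{lem-first-sym}(b), there are finitely many possibilities for $\ee$. Then, for any $p$, take $\aaa=\ee$ and all braided structures. By Lemma~\ref{lem-first-rel}, there are finitely many possibilities for $\bb$. This proves Theorem~\ref{thm-finite}.

\subsection{Proof of Corollaries~\ref*{cor-rank} and~\ref*{cor-split}}\label{sect-proof-cor}
The generic fiber of a lift of $\bb$ is defined over a finitely generated field of characteristic zero, and such a field embeds in $\mathbb{C}$. Over $\mathbb{C}$, Frobenius--Perron dimensions in fusion categories are cyclotomic integers \cite[Section 8]{ENO}. This proves Corollary~\ref{cor-rank}(a). By \cite{JMNR}, there are finitely many braided fusion categories over $\mathbb{C}$ of a given rank. So their fusion rings form a finite list, and Corollary~\ref{cor-rank}(b) follows from (a) and Theorem~\ref{thm-finite}.

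Let us prove Corollary~\ref{cor-split}. Fusion subcategories, and their integrality, are determined by the fusion ring. The M\"uger center of the generic fiber of a lift of $\sss$ is a symmetric fusion category of characteristic zero. It is therefore integral \cite{De2}, hence trivial. This proves (a).

For (b), choose a lift of $\bb$. It restricts to a lift of $\sss$, whose generic fiber is modular by (a). In characteristic zero, a braided fusion category is the product of any modular fusion subcategory and its centralizer \cite[Theorem 3.13]{DGNO}. Let $\bb_0$ be the fusion subcategory of $\bb$ corresponding to this centralizer. The double braiding between $\sss$ and $\bb_0$ is the identity on the generic fiber, hence over $W[\zeta]$, hence over~$\kk$. So the tensor product is a braided tensor functor $\sss\boxtimes\bb_0\to\bb$. It is bijective on isomorphism classes of simple objects, because this is a property of the fusion ring. Therefore it is an equivalence.

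\end{document}
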